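\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\allowdisplaybreaks[1]

\title[Tame actions and a Whitehead lemma]{Tame actions of reductive groups\\ and a Whitehead lemma for polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a nontrivial complex reductive group, possibly finite. We construct a faithful action of $G$ on an affine space $\CC^N$ by \emph{tame} automorphisms which no homeomorphism can linearize, even after adjoining variables. In particular, there is a tame involution whose fixed locus is not contractible. More generally, every action of $G$ on an affine space gives rise to a tame action in which the non-acyclic fixed loci remain non-acyclic.

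Tameness comes from a Whitehead lemma for one-parameter families of polynomial automorphisms. The same lemma gives a version of Smith's stable tameness theorem in which the derivation may depend arbitrarily on an invariant.
\end{abstract}

\maketitle

\section{Statement and conventions}

Let $F$ be a field of characteristic zero and $R$ a commutative $F$-algebra. A \emph{shear} of affine $n$-space over $R$ is a map
\[
 (x_1,\ldots,x_{i-1},\,x_i+p,\,x_{i+1},\ldots,x_n),
\]
where $p$ is a polynomial over $R$ in the variables other than $x_i$. An automorphism is \emph{tame} if it is a product of shears and linear automorphisms. It is \emph{stably tame} if it becomes tame after we adjoin finitely many variables and let it fix them. A coordinate system is tame if it is obtained from a linear one by a tame automorphism. An algebraic action of a group is tame if every element of the group acts by a tame automorphism.

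\smallskip
All automorphisms of the plane over $F$ are tame \cite{Jung}. The Nagata automorphism in three variables is not tame \cite{SU}, but it is stably tame \cite{Smith}. Lamy and Przytycki \cite{LP} showed that tameness is a strong restriction on a finite group in dimension three: every finite group of tame automorphisms is linearizable. Miasnikov and Shestakov \cite{MS} recently proved that the Anick automorphism is tame. They deduced that the non-linearizable $S_3$-action of Freudenburg and Moser-Jauslin \cite{FMJ} on $\CC^4$ is tame as well.

\smallskip
That action is still close to a linear one. Like the examples of Schwarz \cite{Schwarz} and Knop \cite{Knop}, it is an equivariant vector bundle over a representation. Its fixed loci are therefore affine spaces, and its product with a suitable representation is linearizable \cite{BH}. The counterexamples to cancellation in \cite{OpenAI,ADWW} give non-linearizable actions of cyclic groups and tori, but these become linear after one variable is adjoined. One may thus ask whether tameness forces linearity in some weaker sense: for cyclic groups, or stably, or topologically. It does not, for any nontrivial reductive group.

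We write $X^H$ for the fixed locus of $H$ in $X$. A complex variety is \emph{acyclic} if it has the singular homology of a point.

\begin{theorem}\label{thm:main}
Let $G$ be a nontrivial complex reductive group. For some $N$ there is a faithful tame action of $G$ on $\CC^N$ for which the fixed locus of a subgroup of prime order is not acyclic. Neither this action nor its product with any representation of $G$ is conjugate to a linear action by a homeomorphism.
\end{theorem}

In particular, there are such tame automorphisms of every finite order $m\geq2$. The main content of Theorem~\ref{thm:main} is the tameness, and this does not depend on the particular example.

\begin{theorem}\label{thm:transfer}
Let a complex reductive group $G$ act algebraically on an affine space $X$. There is a tame action of $G$ on an affine space $X'$ with the following property: if $H\subset G$ is a reductive subgroup and $X^H$ is not acyclic, then $(X')^H$ is not acyclic.
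\end{theorem}

Nothing is assumed here about the tameness of the given action. The difficulty in proving such a statement is that Whitehead's lemma on commutators of matrices is not available for polynomial automorphisms. Connell \cite{Connell} asked whether every commutator of polynomial automorphisms is stably a product of shears; see also \cite[Section~3]{BEW}. We prove a form of Whitehead's lemma which suffices for our purpose.

A \emph{family} is an automorphism $\Gamma$ of an affine space over a polynomial ring $F[w]$. It has a \emph{fibre} $\Gamma_{\mathfrak p}$ over the residue field of each prime ideal $\mathfrak p$ of $F[w]$, including $\mathfrak p=0$. We write $\Gamma_a$ for the result of substituting $a$ for $w$. The \emph{total map} of the family is the $F$-automorphism
\[
 \widehat\Gamma(w,x)=(w,\Gamma_w(x)).
\]
Let $\cS$ be the set of all fibres $\Gamma_0$ of families whose total map is stably tame. It is a group and contains all stably tame automorphisms. An element of $\cS$ has no evident reason to be stably tame, since a factorization of $\widehat\Gamma$ is allowed to move $w$.

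\begin{theorem}\label{thm:whitehead}
Let $\Phi$ be a family over $F[t]$ with Jacobian determinant $1$, and let $a_1,\ldots,a_r\in F$ be distinct. Suppose that
\begin{enumerate}
\item the fibre of $\Phi$ at every prime other than the $(t-a_i)$ is stably tame;
\item each $\Phi_{a_i}$ belongs to $\cS$, and $\Phi_{a_1}\cdots\Phi_{a_r}\in[\cS,\cS]$.
\end{enumerate}
Then the total map $\widehat\Phi$ is stably tame.
\end{theorem}

The proofs rest on three constructions. The first is an automorphism which is a family in two different ways. The second is a tame coordinate $w$ which is invariant under a linear action. The third is the hypersurface $w=ts$. Theorem~\ref{thm:main} also requires one action with a non-acyclic fixed locus as a starting point. We obtain it from a Koras--Russell threefold in Section~\ref{sec:KR}.

\smallskip
The dimension $N$ given by the proof is large, and we make no attempt to bound it. We do not answer Connell's question itself. Nor do we decide whether every exponential of a locally nilpotent derivation is stably tame; Corollary~\ref{cor:exp} is a partial result in that direction.

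\medskip
We regard automorphisms as point maps and compose them as maps. All of them act on finite subsets of one infinite list of variables, and we identify an automorphism with its extensions that fix further variables. Permutations of the variables are linear, so their order does not affect tameness. From Section~\ref{sec:coordinate} on, $F=\CC$. Homology has integer coefficients, but the arguments of Sections~\ref{sec:coordinate} and~\ref{sec:transfer} are valid for any coefficient ring.

The following theorems are used without proof.
\begin{itemize}
\item[(A)] An automorphism over a regular ring $R$ is stably tame over $R$ if it is stably tame over the residue field of every prime of $R$. This is the main theorem of Berson, van den Essen and Wright \cite{BEW}. The group $\GL_n(F[t])$ is generated by elementary matrices and constant diagonal matrices. Hence \emph{a family all of whose fibres are stably tame has a stably tame total map}.
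\item[(B)] Let $Y\to X$ be a flat morphism of affine varieties, with $X$ smooth, whose fibre over every scheme point is an affine $n$-space. Then the product of $Y$ with some affine space is isomorphic over $X$ to a vector bundle \cite[Corollary~3.5]{Asanuma}.
\item[(C)] A Zariski locally trivial bundle of affine spaces over an affine variety is isomorphic to a vector bundle \cite{BCW}. If $X$ is smooth and affine, every vector bundle on $X\times\CC$ is pulled back from $X$ \cite{Lindel}. In particular, vector bundles on affine spaces are trivial, which is the Quillen--Suslin theorem.
\end{itemize}

\section{An automorphism with two fixed coordinates}

Let $\cS^1$ be the subgroup of $\cS$ consisting of the elements with Jacobian determinant $1$. In this section we place an element of $\cS^1$ and its inverse in two fibres of one family. We first record that tame fibres can be prescribed freely.

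\begin{lemma}\label{lem:interpolation}
Let $\Sigma\subset F$ be finite. For each $c\in\Sigma$, let $\tau_c$ be a stably tame automorphism with Jacobian determinant $1$. There is a product $A$ of shears over $F[t]$ such that $A_c=\tau_c$ for all $c\in\Sigma$.
\end{lemma}

\begin{proof}
Conjugation by a diagonal matrix takes shears to shears, and $\SL_n(F)$ is generated by shears. So each $\tau_c$ is a product of shears in sufficiently many variables. Multiply their added polynomials by a polynomial in $t$ which equals $1$ at $c$ and vanishes on the rest of $\Sigma$. Take the product of the resulting families over $c\in\Sigma$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\varphi\in\cS^1$, let $\Sigma\subset F$ be finite, and let $a,b\in\Sigma$ be distinct. There is a family $K$ over $F[t]$ such that
\begin{enumerate}
\item $K_a=\varphi$, $K_b=\varphi^{-1}$, and $K_c=1$ for the other $c\in\Sigma$;
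\item all fibres of $K$ outside $\Sigma$ are stably tame;
\item $\widehat K$ is stably tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a family $\Gamma$ in the variables $x$ such that $\Gamma_0=\varphi$ and $\widehat\Gamma$ is stably tame. Its Jacobian determinant is a constant, hence equal to $1$. Let $s$ be a new variable and put
\[
 P(t,s,x)=\bigl(t,s,\Gamma_{(t-a)s}(x)\bigr),\qquad
 P'(t,s,x)=\bigl(t,s,\Gamma_{(t-b)s}(x)\bigr),\qquad
 D=P(P')^{-1}.
\]
These maps fix both $s$ and $t$, so either variable can serve as the parameter.

First regard $D$ as a family over $F[s]$ in the variables $(t,x)$. Its fibre at $s=0$ is $\varphi\varphi^{-1}=1$. At any other prime, $s$ is a nonzero element of the residue field. The affine substitution $w=(t-a)s$ then conjugates the fibre of $P$ to $\widehat\Gamma$, and $w=(t-b)s$ does the same for $P'$. Thus every fibre of $D$ is stably tame. By (A), $D$ is stably tame over $F$.

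Now regard $P$, $P'$ and $D$ as families over $F[t]$ in the variables $(s,x)$. The same substitutions, read as changes of the variable $s$, show that all fibres of $P$ except $P_a$, and all fibres of $P'$ except $P'_b$, are stably tame. Also $P_a=P'_b=\varphi$. Therefore
\[
 D_a=\varphi\,(P'_a)^{-1},\qquad D_b=P_b\,\varphi^{-1},
\]
and the remaining fibres of $D$ are stably tame. By Lemma~\ref{lem:interpolation} there are products of shears $A,B$ over $F[t]$ with
\[
 A_a=1,\quad A_b=P_b^{-1},\quad A_c=D_c^{-1},\qquad
 B_a=P'_a,\quad B_b=B_c=1
\]
for all $c\in\Sigma\setminus\{a,b\}$. The family $K=ADB$ has the three properties.
\end{proof}

\section{Commutators and stable tameness}

The passage from Lemma~\ref{lem:pair} to commutators is the usual one in algebraic $K$-theory. Three points of the line take the place of three diagonal blocks.

\begin{proof}[Completion of the proof of Theorem~\ref{thm:whitehead}]
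Observe first that $[\cS,\cS]=[\cS^1,\cS^1]$. Indeed, the Jacobian determinants of two elements of $\cS$ can be corrected by scaling two different new variables, and this does not change their commutator.

Let $\Sigma$ consist of $a_1,\ldots,a_r$ and two further elements of $F$. Consider the group of families $K$ which satisfy (2) and (3) of Lemma~\ref{lem:pair} and have $K_c\in\cS^1$ for all $c\in\Sigma$. Let $I\subset(\cS^1)^\Sigma$ be its image under $K\mapsto(K_c)_{c\in\Sigma}$. By the lemma, $I$ contains every tuple with $\varphi$ in one place, $\varphi^{-1}$ in another, and $1$ elsewhere. In any three places,
\[
 \bigl[(\varphi,\varphi^{-1},1),\,(\psi,1,\psi^{-1})\bigr]=([\varphi,\psi],1,1).
\]
Hence $I$ contains $[\cS^1,\cS^1]^\Sigma$. Modulo this subgroup, the tuples supplied by the lemma generate all tuples with product $1$. So $I$ contains every tuple whose product lies in $[\cS^1,\cS^1]$.

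Choose $K$ in our group with $K_{a_i}=\Phi_{a_i}$ for all $i$ and with trivial fibres at the two further points. Every fibre of $K^{-1}\Phi$ is stably tame, so its total map is stably tame by (A). Since $\widehat K$ is stably tame, so is $\widehat\Phi$.
\end{proof}

\begin{corollary}\label{cor:suspension}
Let $G$ be a group of stably tame automorphisms of the form $g(w,x)=(w,g_w(x))$. For every $g\in[G,G]$, the automorphism
\[
 g^\sharp(t,s,x)=\bigl(t,s,g_{ts}(x)\bigr)
\]
is stably tame.
\end{corollary}

\begin{proof}
Regard $g^\sharp$ as a family over $F[t]$. It has Jacobian determinant $1$. Its fibre at $t=0$ is $g_0$, which belongs to $[\cS,\cS]$. Every other fibre is linearly conjugate to $g$. Apply Theorem~\ref{thm:whitehead} with $r=1$.
\end{proof}

Smith's argument \cite{Smith} replaces a parameter $u$ by an invariant $\theta$ in the flow $\exp(uD)$. It depends on the additivity of this flow in $u$. Corollary~\ref{cor:suspension} removes that requirement at the cost of a summand $ts$.

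\begin{corollary}\label{cor:exp}
Let $D_u$ be a locally nilpotent $F[u]$-derivation of $F[u][x_1,\ldots,x_n]$ which annihilates $\theta\in F[x_1,\ldots,x_n]$. Suppose that $\exp(rD_u)$ is stably tame as an $F$-automorphism in the variables $(u,r,x)$. Then $\exp(D_{\theta+ts})$ is stably tame.
\end{corollary}

\begin{proof}
Put $w=u-\theta$. The coordinate system $(w,r,x)$ is tame. Both $\exp(rD_u)$ and the translation $r\mapsto r+1$ fix $w$, and a commutator of these two maps is $\exp(D_u)=\exp(D_{\theta+w})$. Now apply Corollary~\ref{cor:suspension}.
\end{proof}

For example, take $\theta=xz-y^2$ and
\[
 D_u(p)=\det\frac{\partial(\theta,\ u^2z+2ux^2y+x^5,\ p)}{\partial(x,y,z)}.
\]
The derivation $D_0$ is triangular. For $u\ne0$, the derivation $D_u$ is linear and nilpotent in the triangular coordinates $(x,\ y+x^3/u,\ z+2x^2y/u+x^5/u^2)$. So the hypothesis holds by (A), and $\exp(D_{\theta+ts})$ is stably tame. Its restriction to $t=s=0$ is the exponential of Freudenburg's derivation of rank three \cite{Freudenburg}. We make no claim about the stable tameness of this restriction.

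\section{An invariant tame coordinate}\label{sec:coordinate}

We shall apply Corollary~\ref{cor:suspension} to a linear action written in nonlinear tame coordinates $(w,x)$, where $w$ is invariant. Although the action is linear, its restriction to the affine space $w=0$ can have complicated fixed loci.

Throughout this section $G$ is reductive and $H$ is a reductive subgroup. Taking $H$-invariants is exact. Hence fixed loci in smooth varieties are smooth. Moreover, an equivariant map which is transverse to an invariant smooth subvariety remains transverse on the fixed loci.

We need two standard facts. The first is the usual method of comparing embeddings, as in \cite{Kaliman}. The second underlies the computation of the homology of affine modifications in \cite{KZ}.

\begin{lemma}\label{lem:embedding}
Let $j_1$ and $j_2$ be closed embeddings of an $R$-scheme into two affine spaces over $R$. In the product of these spaces, $(j_1,0)$ is carried to $(0,j_2)$ by a product of shears over $R$.
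\end{lemma}

\begin{proof}
Choose polynomial maps $\alpha,\beta$ with $\alpha j_1=j_2$ and $\beta j_2=j_1$. Apply $(p,q)\mapsto(p,q+\alpha(p))$ and then $(p,q)\mapsto(p-\beta(q),q)$.
\end{proof}

\begin{lemma}\label{lem:thom}
Let $\rho\colon Y\to M$ be a morphism of smooth complex varieties, transverse to a closed smooth subvariety $Z\subset M$. Suppose that $Y\setminus\rho^{-1}(Z)\to M\setminus Z$ is a homology isomorphism. Then $\rho$ is a homology isomorphism if and only if $\rho^{-1}(Z)\to Z$ is one.
\end{lemma}

\begin{proof}
By the long exact sequences of the pairs, $\rho$ is a homology isomorphism if and only if
\[
 H_*(Y,Y\setminus\rho^{-1}(Z))\longrightarrow H_*(M,M\setminus Z)
\]
is bijective. Let $Z_i$ be the components of $Z$, of codimensions $c_i$. By transversality and the Thom isomorphism, this map is the direct sum of the maps $H_{*-2c_i}(\rho^{-1}(Z_i))\to H_{*-2c_i}(Z_i)$.
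\end{proof}

\subsection{The coordinate attached to a trivial family}
An \emph{admissible pair} $(Z,u)$ consists of a smooth affine $G$-variety $Z$, possibly disconnected, and an invariant function $u$, subject to the following condition. Putting $Z_0=u^{-1}(0)$, there is an isomorphism $Z\cong\CC\times Z_0$ under which $u$ is the first projection. This isomorphism is not required to be equivariant.

\begin{lemma}\label{lem:coordinate}
Let $(Z,u)$ be an admissible pair. There are a representation $W$ of $G$ and a tame coordinate system on $W$ whose first member $w$ is invariant, with the following property. For $Y=w^{-1}(0)$ and every reductive $H\subset G$, the locus $Y^H$ is acyclic if and only if the inclusion $Z_0^H\subset Z^H$ is a homology isomorphism.
\end{lemma}

\begin{proof}
Choose an equivariant closed embedding $j$ of $Z$ into a representation $V$, and any closed embedding $Z_0\subset\CC^q$. Embed $Z$ by $(u,j,0)$ in the representation
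\[
 M=\CC\times V\times\CC^q,
\]
where $G$ acts trivially on the outer factors. We denote the first coordinate of $M$ again by $u$. Apply Lemma~\ref{lem:embedding} over $\CC[u]$ to $j$ and to the embedding $Z\cong\CC\times Z_0\subset\CC\times\CC^q$. It gives a tame coordinate system $(u,\xi)$ on $M$ in which the ideal $J$ of $Z$ is generated by polynomials $f_1,\ldots,f_c$ in $\xi$ alone. We take them linearly independent.

Let $U\subset J$ be a finite-dimensional $G$-stable subspace containing these polynomials. Put
\[
 W=M\times U,\qquad w(p,\eta)=u(p)-\eta(p).
\]
The function $w$ is invariant. Extend $f_1,\ldots,f_c$ to a basis $f_1,\ldots,f_d$ of $U$, and let $\eta_1,\ldots,\eta_d$ be the corresponding linear coordinates. For $k>c$ write $f_k=\sum_{i\le c}a_{ki}f_i$ with $a_{ki}\in\cO(M)$. Then
\[
 w=u-\sum_{i\le c}\eta_i'f_i(\xi),\qquad\text{where}\quad
 \eta_i'=\eta_i+\sum_{k>c}a_{ki}\eta_k.
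\]
Replacing $\eta_i$ by $\eta_i'$ is a shear, and so is the subsequent replacement of $u$ by $w$. Thus
\[
 (w,\ \xi,\ \eta'_1,\ldots,\eta'_c,\ \eta_{c+1},\ldots,\eta_d)
\]
is a tame coordinate system on $W$.

Let $\rho\colon Y\to M$ be the projection. The functions $\xi$ are part of a coordinate system on $Y$, and $Z$ is defined by equations in $\xi$. Hence $\rho$ is transverse to $Z$, and its restriction
\[
 Y^H=\{(p,\eta)\in M^H\times U^H:\ \eta(p)=u(p)\}\longrightarrow M^H
\]
is transverse to $Z^H$. If $p\in M^H\setminus Z$, then evaluation at $p$ is a nonzero $H$-invariant linear form on $U$, so it is nonzero on $U^H$. Therefore $Y^H$ is a bundle of affine spaces over $M^H\setminus Z^H$. The preimage of $Z^H$ is $Z_0^H\times U^H$. Since $M^H$ is a vector space, the assertion follows from Lemma~\ref{lem:thom}.
\end{proof}

\subsection{Deformation to the normal bundle}
Every action on an affine space produces an admissible pair. We use an extended Rees algebra, as in Asanuma's work on linearization \cite{Asanuma99}.

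\begin{lemma}\label{lem:rees}
Let $G$ act on an affine space $X$. There is an admissible pair $(Z,u)$ such that $Z_0$ is an affine space and, for every reductive $H\subset G$, the inclusion $Z_0^H\subset Z^H$ is a homology isomorphism if and only if $X^H$ is acyclic.
\end{lemma}

\begin{proof}
Embed $X$ equivariantly as a closed subvariety of a representation $V$. By Lemma~\ref{lem:embedding}, after adding a trivial summand to $V$ there are polynomial coordinates $(x,y)$ on $V$ in which the ideal $J$ of $X$ is generated by the variables $y$. Put
\[
 Z=\Spec\cO(V)[u,J/u].
\]
This is a $G$-variety with coordinates $(u,x,y/u)$, so $(Z,u)$ is admissible and $Z_0$ is an affine space. Equivariantly, $Z_0$ is the normal bundle of $X$ and $Z\setminus Z_0=\CC^*\times V$. Thus $Z_0^H$ is homotopy equivalent to $X^H$, and
\[
 Z^H\setminus Z_0^H=\CC^*\times V^H.
\]
The function $u$ is a submersion on $Z^H$. In particular, $Z^H$ is nonempty and connected.

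If $X^H$ is acyclic, Lemma~\ref{lem:thom} applied to $u\colon Z^H\to\CC$ and the point $0$ shows that $Z^H$ is acyclic. The inclusion is then a homology isomorphism.

Conversely, suppose that the inclusion is a homology isomorphism. Then $Z_0^H$ is nonempty and connected. For $i\geq1$ the Thom isomorphism and the exact sequence of the pair give
\[
 H_i(Z_0^H)\cong H_{i+2}(Z^H,\CC^*\times V^H)\cong H_{i+2}(Z^H)\cong H_{i+2}(Z_0^H).
\]
Homology vanishes in large degrees, so all these groups are zero. Hence $X^H$ is acyclic.
\end{proof}

\section{Passing to a tame action}\label{sec:transfer}

\begin{lemma}\label{lem:derived}
Let a reductive group $G$ act on an affine space $X$. There is an action of $G$ on an affine space $X'$ in which every element of $[G,G]$ is stably tame. For every reductive $H\subset G$, the locus $(X')^H$ is acyclic if and only if $X^H$ is acyclic.
\end{lemma}

\begin{proof}
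Lemmas~\ref{lem:rees} and~\ref{lem:coordinate} give a representation $W$ with tame coordinates $(w,x)$, where $w$ is invariant. For $Y=w^{-1}(0)$, the locus $Y^H$ is acyclic exactly when $X^H$ is. Put
\[
 X'=\{(p,t,s)\in W\times\CC^2:\ w(p)=ts\},
\]
and let $G$ fix $t$ and $s$. This is an affine space with coordinates $(t,s,x)$.

In the coordinates $(w,x)$, an element $g\in G$ is a tame conjugate of a linear map, and it fixes $w$. It acts on $X'$ by $g^\sharp$. The first assertion is therefore Corollary~\ref{cor:suspension}.

The projection $(X')^H\to W^H\times\CC$ given by $(p,t,s)\mapsto(p,t)$ is an isomorphism over $t\neq0$. It is transverse to the hyperplane $t=0$, because $t$ is an invariant coordinate on $X'$. The preimage of this hyperplane is $Y^H\times\CC$. By Lemma~\ref{lem:thom}, $(X')^H$ is acyclic if and only if $Y^H$ is.
\end{proof}

To reach the elements outside $[G,G]$, we place $G$ in the commutator subgroup of a wreath product.

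\begin{proof}[Completion of the proof of Theorem~\ref{thm:transfer}]
Let $\pi\colon G\to A=G/[G,G]$ be the quotient map. The group $A$ is diagonalizable, and a maximal torus $T$ of $G$ maps onto its identity component $A^\circ$. A surjection of tori splits up to isogeny. So there is a homomorphism $\kappa\colon A^\circ\to T$ such that $\pi\kappa$ is the $m_1$-th power map for some $m_1\geq1$. Put
\[
 m_2=[A:A^\circ],\qquad m=m_1m_2,\qquad \chi(g)=\kappa\bigl(\pi(g)^{m_2}\bigr).
\]
Then $\chi\colon G\to T$ is a homomorphism and $\pi(\chi(g))=\pi(g)^m$.

The reductive group $\widetilde G=G^{m+1}\rtimes S_{m+1}$ acts on the affine space $X^{m+1}$. Embed $G$ in $\widetilde G$ by
\[
 g\longmapsto\bigl(g,\ldots,g,\chi(g)^{-1}\bigr).
\]
The factors of $G^{m+1}$ are conjugate in $\widetilde G$, and the product of the displayed entries lies in $[G,G]$. Hence the image of $G$ lies in $[\widetilde G,\widetilde G]$. The fixed locus of the image of $H$ is
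\[
 (X^H)^m\times X^{\chi(H)}.
\]
It is either empty or has $X^H$ as a retract. So it is not acyclic when $X^H$ is not. Apply Lemma~\ref{lem:derived} to $\widetilde G$ and restrict the resulting action to $G$. We obtain an action with the required fixed loci in which every element is stably tame.

It remains to choose the number of new variables uniformly. Let $G_l$ be the subgroup of elements which are tame after $l$ variables are adjoined. Bounding the number and the degrees of the factors, and using Chevalley's theorem, we see that $G_l$ is a countable union of constructible sets. The $G_l$ cover $G$, and $\CC$ is uncountable. Hence one of these constructible sets contains a nonempty open subset of the identity component $G^\circ$. Such a subset generates $G^\circ$. Since $G/G^\circ$ is finite, $G_l=G$ for large $l$. Adjoining $l$ variables does not change the homology of the fixed loci.
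\end{proof}

\section{The Koras--Russell threefolds}\label{sec:KR}

We now supply an action to which Theorem~\ref{thm:transfer} can be applied. For odd $e=2d+1\geq1$ let
\[
 X_e=\{x^2y=x+z^2-t^e\}\subset\CC^4.
\]
Solving for $t$ gives $X_1\cong\CC^3$. For $e\ge3$ these varieties are Koras--Russell threefolds \cite{KR}, and $X_3$ is the Russell cubic. We need the following fact. It is recorded as unknown for $e=3$ in \cite[Section~1.1]{ADWW}, so we prove it in full.

\begin{lemma}\label{lem:KR}
The variety $X_e\times\CC^m$ is an affine space for some $m$.
\end{lemma}

The function $t\colon X_e\to\CC$ is smooth, since the partial derivatives $2xy-1$ and $x^2$ have no common zero. Its zero fibre $S_0=\{x^2y=x+z^2\}$ does not depend on $e$. We compare $X_1$ with $X_e$ first away from this fibre and then along it.

\subsection{Comparison with a quadric}
Put $v=1-xy$. The equation of $X_e$ becomes $z^2+xv=t^e$, that is,
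\[
 q_e^2=t^e,\qquad\text{where}\quad q_e=\begin{pmatrix}z&x\\v&-z\end{pmatrix}.
\]
Let $X_e^*$ be the open set $t\neq0$, and define
\[
 Q=\{(t,q)\in\CC^*\times\mathfrak{sl}_2:\ q^2=t\},\qquad
 \pi_e=(t,\,t^{-d}q_e)\colon X_e^*\to Q.
\]
The next lemma is an instance of Danielewski's construction. Dubouloz \cite{Dubouloz} applied that construction to the Russell cubic over $t\neq0$.

\begin{lemma}\label{lem:cylinder}
There is an isomorphism $X_e^*\times\CC\cong Q\times\CC$, preserving $t$, whose $Q$-component restricts to $\pi_e$ on $X_e^*\times\{0\}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the coordinate on the factor $\CC$. Make the triangular substitution
\[
 z'=z+\sigma x,\qquad v'=v-2\sigma z-\sigma^2x,\qquad y'=y-\sigma^2.
\]
The equations $z^2+xv=t^e$ and $v+xy=1$ become
\[
 z'^2+xv'=t^e,\qquad xy'+2z'\sigma=1-v'.
\]
After division of $x,z',v'$ by $t^d$, the first equation defines $Q$. It also shows that the row $(x,2z')$ is unimodular on $Q$, so this row can be completed to an invertible matrix. The second equation is linear in $(y',\sigma)$, and it therefore defines a trivial bundle of lines over $Q$.
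\end{proof}

\subsection{Comparison along the zero fibre}
Fix $e\geq3$. Let $A=\cO(X_1)$, let $\widehat A$ be its $t$-adic completion, and put $B=\widehat A[1/t]$. Since $X_e$ is smooth over $\CC[t]$, the identity of $S_0$ lifts to a $\CC[t]$-morphism
\[
 \iota\colon\Spec\widehat A\longrightarrow X_e.
\]
We obtain two traceless matrices over $B$,
\[
 q=q_1,\qquad q'=t^{-d}\iota^*q_e,\qquad q^2=q'^2=t.
\]

\begin{lemma}\label{lem:conjugate}
There are a polynomial map $\Omega\colon\CC^k\to\SL_2$ and a point $b\in B^k$ such that $\Omega(b)\,q\,\Omega(b)^{-1}=q'$.
\end{lemma}

\begin{proof}
The traceless matrix $t^dq'-q$ is divisible by $t$ over $\widehat A$, so its square is a scalar in $t^2\widehat A$. Expanding the square gives
\[
 qq'+q'q=t^{1-d}\beta,\qquad \beta\in1+t\widehat A.
\]
By Hensel's lemma, the equation $t^{2d}\mu^2-\beta\mu+1=0$ has a root $\mu\in1+t\widehat A$. Put $\lambda=t^d\mu$. Then $qq'+q'q=t(\lambda+\lambda^{-1})$, and $\lambda-\lambda^{-1}$ is a unit of $B$. Define
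\[
 n=\frac{q'-\lambda^{-1}q}{\lambda-\lambda^{-1}},\qquad
 n'=\frac{\lambda q-q'}{t(\lambda-\lambda^{-1})}.
\]
Direct multiplication gives
\[
 n^2=n'^2=0,\qquad nn'+n'n=1,\qquad q=n+tn',\qquad q'=\lambda n+t\lambda^{-1}n'.
\]
Thus $n,n',nn',n'n$ multiply like the matrix units $e_{12},e_{21},e_{11},e_{22}$. With respect to them,
\[
 q=\begin{pmatrix}0&1\\t&0\end{pmatrix},\qquad
 q'=\begin{pmatrix}0&\lambda\\t/\lambda&0\end{pmatrix}.
\]
For a unit $a\in B$ put
\[
 h(a)=(1+an)(1-a^{-1}n')(1+an)=\begin{pmatrix}0&a\\-1/a&0\end{pmatrix}.
\]
The element $\mu$ is a square in $\widehat A$. If $d$ is odd, choose $a$ with $a^2=-\lambda/t$; then $h(a)$ conjugates $q$ to $q'$. If $d$ is even, choose $a$ with $a^2=\lambda$; then $h(a)h(-1)=\operatorname{diag}(a,a^{-1})$ does so. In both cases the conjugating matrix is a product of factors $1+cn$ and $1+cn'$ with $c\in B$.

We must express these factors as values of a polynomial map. In the original basis write
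\[
 n=\begin{pmatrix}n_0&n_1\\n_2&-n_0\end{pmatrix},\qquad\text{and put}\quad
 \nu(\alpha,\gamma)=\begin{pmatrix}\alpha\gamma&\alpha^2\\-\gamma^2&-\alpha\gamma\end{pmatrix}.
\]
The relation $n_0^2=-n_1n_2$ gives $\nu(n_1,n_0)=n_1n$ and $\nu(n_0,-n_2)=-n_2n$. The entries of $n$ generate the unit ideal, since $nn'+n'n=1$. Hence $n_1$ and $n_2$ already generate it. Writing $c=c_1n_1-c_2n_2$, we get
\[
 1+cn=\bigl(1+c_1\nu(n_1,n_0)\bigr)\bigl(1+c_2\nu(n_0,-n_2)\bigr).
\]
The same argument applies to $n'$. The map $(c,\alpha,\gamma)\mapsto1+c\,\nu(\alpha,\gamma)$ sends $\CC^3$ to $\SL_2$. Let $\Omega$ be a product of sufficiently many copies of it, in independent variables.
\end{proof}

\subsection{Extending the comparison across the zero fibre}

\begin{proof}[Proof of Lemma~\ref{lem:KR}]
We may assume $e\geq3$. Using Lemma~\ref{lem:cylinder} twice, form the composite
\[
 \Pi^\circ\colon\ (X_1^*\times\CC)\times\CC^k\times\CC\ \cong\ (Q\times\CC)\times\CC^k\times\CC
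 \ \longrightarrow\ Q\times\CC\ \cong\ X_e^*\times\CC\ \longrightarrow\ X_e^*.
\]
Here the middle arrow is
\[
 \bigl((t,q),\,r,\,\omega,\,r'\bigr)\longmapsto\bigl((t,\Omega(\omega)q\Omega(\omega)^{-1}),\,r'\bigr),
\]
which is an automorphism followed by a projection. So $\Pi^\circ\colon X_1^*\times\CC^{k+2}\to X_e^*$ is a trivial bundle with fibre $\CC^{k+2}$, and it preserves $t$.

For each coordinate function $f\in\{x,y,z\}$ on $X_e$, the function $f\circ\Pi^\circ$ is a polynomial $P_f(\xi)$ in $k+2$ variables over $A[1/t]$. The $B$-point $(\iota,0)$ of $X_e^*\times\CC$ corresponds to a point $((t,q'),r')$ of $Q\times\CC$. Put $\zeta=(0,b,r')\in B^{k+2}$. Lemmas~\ref{lem:cylinder} and~\ref{lem:conjugate} give
\[
 P_f(\zeta)=\iota^*f\in\widehat A.
\]
By Taylor expansion, for large $l$ and all three $f$,
\begin{equation}\label{eq:taylor}
 P_f(\zeta+t^l\xi)\in\iota^*f+t\widehat A[\xi].
\end{equation}
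Choose $\zeta_0\in A[1/t]^{k+2}$ with $\zeta_0-\zeta\in t^l\widehat A^{\,k+2}$. Translating $\xi$ shows that \eqref{eq:taylor} still holds with $\zeta_0$ in place of $\zeta$. The coefficients of $P_f(\zeta_0+t^l\xi)$ then lie in $A[1/t]\cap\widehat A=A$. These three polynomials, together with $t$, define a morphism
\[
 \Pi\colon X_1\times\CC^{k+2}\longrightarrow X_e.
\]

Over $t\ne0$, the morphism $\Pi$ differs from $\Pi^\circ$ by the automorphism $\xi\mapsto\zeta_0+t^l\xi$. Over $t=0$ it is the projection $S_0\times\CC^{k+2}\to S_0$, by \eqref{eq:taylor}. All its fibres are therefore affine spaces of dimension $k+2$. A morphism of smooth varieties with fibres of the expected dimension is flat, so (B) applies. Since $X_1\cong\CC^3$, some vector bundle over $X_e$ has an affine space as its total space.

In particular, $X_e$ is a retract of an affine space. Every vector bundle on $X_e$ is the restriction of its pullback to that space, and so it is trivial by (C). The affine space just found is thus $X_e\times\CC^m$.
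\end{proof}

\subsection{The fixed surfaces}
Let $\mu_p\subset\CC^*$ be the subgroup of order $p$.

\begin{lemma}\label{lem:seed}
For every prime $p$ there is an action of $\CC^*$ on an affine space $E$, with a fixed point, such that $H_1(E^{\mu_p})\neq0$.
\end{lemma}

\begin{proof}
Take any odd $e\geq3$ if $p=2$, and take $e=p$ otherwise. Let $E=X_e\times\CC^m$ as in Lemma~\ref{lem:KR}. Let $\CC^*$ act trivially on $\CC^m$, and on $X_e$ by
\[
 \lambda\cdot(x,y,z,t)=(\lambda^{2e}x,\ \lambda^{-2e}y,\ \lambda^ez,\ \lambda^2t).
\]
The origin is fixed. The fixed locus of $\mu_p$ in $X_e$ is given by $z=0$ if $p=2$, and by $t=0$ otherwise. In both cases it is a smooth surface
\[
 S=\{x^2y=x\pm\tau^r\},
\]
with $r=e$ and $r=2$ respectively. The complement of the line $x=\tau=0$ in $S$ is $\CC^*\times\CC$, with coordinates $(x,\tau)$. The function $x$ vanishes to order $r$ along this line. By the Thom isomorphism, the homology sequence of the pair reduces to
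\[
 0\longrightarrow H_2(S)\longrightarrow\ZZ\xrightarrow{\ r\ }\ZZ\longrightarrow H_1(S)\longrightarrow0.
\]
Thus $H_1(S)=\ZZ/r$, and the other reduced homology groups vanish.
\end{proof}

\section{The actions of reductive groups}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
We first find an action of $G$ on an affine space, not necessarily tame, with a non-acyclic fixed locus for some subgroup $H$ of prime order.

Suppose that $G$ is finite. Choose a subgroup $H\cong\mu_p$, and let $E$ be as in Lemma~\ref{lem:seed}. The group $G$ acts by right translations on the affine space
\[
 X=\{f\colon G\to E:\ f(hg)=h\cdot f(g)\ \text{for all } h\in H,\ g\in G\}\cong E^{[G:H]}.
\]
The locus $X^H$ is a product indexed by the double cosets of $H$. Every factor is nonempty because $E$ has a fixed point. The factor belonging to the coset $H$ is $E^H$. Hence $X^H$ is not acyclic.

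Suppose that $G$ is infinite. Choose a subgroup $T\cong\CC^*$, and let $H=\mu_2\subset T$. Apply Lemma~\ref{lem:rees} to the $T$-action of Lemma~\ref{lem:seed} with $p=2$. We obtain an admissible pair $(Z,u)$ for $T$ such that $Z_0$ is an affine space and $H_*(Z^H,Z_0^H)\neq0$. Put
\[
 Z'=G\times^TZ.
\]
This is a smooth affine $G$-variety, and $u$ defines an invariant function on it. Principal $T$-bundles are Zariski locally trivial, so $Z'\to(G/T)\times\CC$ is a Zariski locally trivial bundle of affine spaces. By (C) it is a vector bundle pulled back from $G/T$. Thus $(Z',u)$ is admissible for $G$.

Let $L$ be the identity component of the centralizer of $H$; it contains $T$. The tangent space of $(G/T)^H$ at any point is the image of $(\operatorname{Lie}G)^H=\operatorname{Lie}L$. Hence the $L$-orbits in $(G/T)^H$ are open, and $L/T$ is a connected component. Over this component, the pair $((Z')^H,(Z'_0)^H)$ is the bundle
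\[
 \bigl(L\times^TZ^H,\ L\times^TZ_0^H\bigr)\longrightarrow L/T.
\]
Its structure group is connected. By the Serre spectral sequence, the lowest nonzero relative homology group of the fibre survives in the total pair. So $(Z'_0)^H\subset(Z')^H$ is not a homology isomorphism. Lemma~\ref{lem:coordinate} now gives an action of $G$ on an affine space $Y$ such that $Y^H$ is not acyclic.

In either case, Theorem~\ref{thm:transfer} gives a tame action with a non-acyclic $H$-fixed locus. Taking the product with a representation preserves tameness and multiplies this locus by a vector space. In particular, we can make the action faithful. Finally, all fixed loci of a linear action are contractible, and conjugation by a homeomorphism preserves this property.
\end{proof}

\begin{corollary}
There are infinitely many tame involutions of complex affine spaces, no two of which become conjugate by a homeomorphism after adjoining variables.
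\end{corollary}

\begin{proof}
Take $p=2$ and an odd prime $e$ in Lemma~\ref{lem:seed}. For $G=\mu_2$, the proof of Theorem~\ref{thm:transfer} applies with $m=2$ and trivial $\chi$. Use Lemma~\ref{lem:derived} with coefficients in $\ZZ/\ell$, where $\ell$ is prime. The fixed locus of the resulting tame involution is acyclic modulo $\ell$ exactly when the surface $S$ is, that is, exactly when $\ell\neq e$. Hence the fixed locus determines $e$.
\end{proof}

\section{Use of AI}

The arguments and the text of this paper were produced by an AI system. They have not been checked by computer algebra or by a proof assistant.

\begin{thebibliography}{99}

\bibitem{Asanuma} T.~Asanuma, \emph{Polynomial fibre rings of algebras over Noetherian rings}, Invent. Math. \textbf{87} (1987), 101--127.

\bibitem{Asanuma99} T.~Asanuma, \emph{Non-linearizable algebraic $k^*$-actions on affine spaces}, Invent. Math. \textbf{138} (1999), 281--306.

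\bibitem{ADWW} A.~Asok, A.~Dubouloz, M.~Wendt and T.~Wittich, \emph{On biregular cancellation: reconsidering the theorem economy}, arXiv:2612.13509.

\bibitem{BCW} H.~Bass, E.~H.~Connell and D.~Wright, \emph{Locally polynomial algebras are symmetric algebras}, Invent. Math. \textbf{38} (1977), 279--299.

\bibitem{BH} H.~Bass and W.~Haboush, \emph{Some equivariant $K$-theory of affine algebraic group actions}, Comm. Algebra \textbf{15} (1987), 181--217.

\bibitem{BEW} J.~Berson, A.~van den Essen and D.~Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. \textbf{230} (2012), 2176--2197; arXiv:0707.3151.

\bibitem{Connell} E.~H.~Connell, \emph{A $K$-theory for the category of projective algebras}, J. Pure Appl. Algebra \textbf{5} (1974), 281--292.

\bibitem{Dubouloz} A.~Dubouloz, \emph{The cylinder over the Koras--Russell cubic threefold has a trivial Makar-Limanov invariant}, Transform. Groups \textbf{14} (2009), 531--539.

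\bibitem{Freudenburg} G.~Freudenburg, \emph{Actions of $\mathbb G_a$ on $\mathbb A^3$ defined by homogeneous derivations}, J. Pure Appl. Algebra \textbf{126} (1998), 169--181.

\bibitem{FMJ} G.~Freudenburg and L.~Moser-Jauslin, \emph{A nonlinearizable action of $S_3$ on $\CC^4$}, Ann. Inst. Fourier \textbf{52} (2002), 133--143.

\bibitem{Jung} H.~W.~E.~Jung, \emph{\"Uber ganze birationale Transformationen der Ebene}, J. Reine Angew. Math. \textbf{184} (1942), 161--174.

\bibitem{Kaliman} S.~Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. \textbf{113} (1991), 325--334.

\bibitem{KZ} S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem{Knop} F.~Knop, \emph{Nichtlinearisierbare Operationen halbeinfacher Gruppen auf affinen R\"aumen}, Invent. Math. \textbf{105} (1991), 217--220.

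\bibitem{KR} M.~Koras and P.~Russell, \emph{Contractible threefolds and $\CC^*$-actions on $\CC^3$}, J. Algebraic Geom. \textbf{6} (1997), 671--695.

\bibitem{LP} S.~Lamy and P.~Przytycki, \emph{Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es}, Ann. H. Lebesgue \textbf{4} (2021), 605--651.

\bibitem{Lindel} H.~Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. \textbf{65} (1981), 319--323.

\bibitem{MS} A.~Miasnikov and I.~Shestakov, \emph{Tameness of the Anick automorphism and the Freudenburg--Moser-Jauslin involution}, arXiv preprint, October 2026.

\bibitem{OpenAI} OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Schwarz} G.~W.~Schwarz, \emph{Exotic algebraic group actions}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989), 89--94.

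\bibitem{SU} I.~Shestakov and U.~Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004), 197--227.

\bibitem{Smith} M.~K.~Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra \textbf{58} (1989), 209--212.

\end{thebibliography}

\end{document}
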